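\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dif}{\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[Sharp H\"older regularity of stationary solutions]{Sharp H\"older regularity of stationary solutions to the stochastic Euler equations}
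\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to endpoints, which moments of order $p\ge1$ of H\"older norms can be finite for a stationary solution to the Euler equations on $\T^d$, $d\ge2$, with additive noise. For every homogeneous trace class noise there are infinitely many ergodic stationary solutions in $C(\R,C^\vartheta)$, for each $\vartheta<1/3$. The critical exponent for $\E\|u(t)\|_{C^\vartheta}<\infty$ in this class of noises is larger: it equals $\sqrt2-1$. For a noise of spatial regularity $s$ it equals $\min\{1,\sqrt{2+2s}-1\}$. Existence follows from an adaptive convex integration scheme, and non-existence from a new obstruction created by the noise.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the stochastic Euler equations
\begin{equation}\label{eul}
\dif u+\dv(u\otimes u)\,\dif t+\nabla P\,\dif t=\dif B,\qquad \dv u=0,
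\end{equation}
on $\T^d=\R^d/(2\pi\Z)^d$, $d\ge2$. The force $B$ is a two-sided Wiener process with values in the mean zero, divergence-free fields of $H^{-1}$. It need not be of trace class in $L^2$. We use the notion of solution of \cite{LZ24}.

\begin{definition}
A solution to \eqref{eul} consists of a stochastic basis $(\Omega,\mathcal F,(\mathcal F_t)_{t\in\R},\bP)$ for which $B$ is a Wiener process, and an adapted divergence-free field $u\in C(\R\times\T^d)$ such that, almost surely,
\[
\langle u(t)-u(t'),\varphi\rangle=\int_{t'}^t\langle u\otimes u,\nabla\varphi\rangle\,\dif r+\langle B(t)-B(t'),\varphi\rangle
\]
for all $t'<t$ and all smooth divergence-free $\varphi$.
\end{definition}

Without noise, energy is conserved above the H\"older exponent $1/3$ \cite{CET94}. Convex integration \cite{DLS13} shows that this fails below $1/3$ \cite{Ise18,BDSV19,GR24}. For \eqref{eul} with $d=3$, Hofmanov\'a, Zhu and Zhu \cite{HZZ22} found stationary solutions in a Sobolev space of small positive order. L\"u and Zhu \cite{LZ24} obtained global and stationary solutions in $C(\R,C^\vartheta)$, with a finite moment of the H\"older norm. They assume that the covariance $GG^*$ satisfies
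\begin{equation}\label{LZ}
\mathrm{Tr}\big((-\Delta)^{3/2+\sigma}GG^*\big)<\infty,\qquad \sigma>0,
\end{equation}
and their exponent is $\vartheta<\min\{\sigma/(120\cdot7^5),1/(3\cdot7^5)\}$. Kinra and Koley \cite{KK24} improved the exponent, which stayed far below $1/3$. L\"u, L\"u and Zhu \cite{LLZ25} reached every $\vartheta<1/3$ for the Cauchy problem with a smoother noise, by a construction with stopping times that does not give stationary solutions. Other recent results on dissipative solutions are in \cite{PT25,CZ26,LiZ26}.

Two questions remain.
\begin{enumerate}
\item[(i)] How regular can the paths of a stationary solution be?
\item[(ii)] For which $p$ and $\vartheta$ can a stationary solution satisfy $\E\|u(t)\|^p_{C^\vartheta}<\infty$?
\end{enumerate}
We answer both, up to endpoints. The answer to (ii) exceeds $1/3$ for small $p$, and it is not determined by the energy balance.

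Our construction combines several known ideas. We restart classical solutions on short intervals, as in \cite{Ise18}, and compare them through a potential, as in \cite{BDSV19}. The resulting jumps are removed by modulated shear waves that are switched on and off. This goes back to Shnirelman \cite{Shn97}. As in \cite{GR24}, only one direction is used at a time. Each wave is corrected to high order by nonlinear geometric optics; see \cite{Che06} and, for a recent use, \cite{ABC26}. Errors are therefore concentrated in time, a device familiar from \cite{BDS16,CL22,DRH22}, and they follow the $\beta$-model \cite{FSN78}, of which a spatial version appears in \cite{NV23}. It\^o integrals along the flow were also used in \cite{CZ26}. The main new ingredient is a rule that chooses the frequency and the duration of each wave from the observed size of the jump. It defines the iteration for every path of the noise, and it turns out to be optimal.

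\subsection{Main results}
Let $\Delta_j$ be the Littlewood--Paley blocks and let $s>-1/2$. We say that $B$ has \emph{regularity $s$} if
\begin{equation}\label{Hs}
\sup_{j\ge0}\sup_{x\in\T^d}4^{js}\,\E|\Delta_jB(1,x)|^2<\infty.
\end{equation}
It has \emph{exact regularity $s$} if, in addition, $\limsup_j4^{js'}\E\|\Delta_jB(1)\|_{L^2}^2=\infty$ for all $s'>s$. By Bernstein's inequality, \eqref{LZ} implies regularity $\sigma$ when $d=3$. Every spatially homogeneous trace class noise has regularity $0$. The covariance $(-\Delta)^{-s-d/2}\log^{-2}(2-\Delta)$ has exact regularity $s$, and it is of trace class for $s\ge0$.

A \emph{profile} is a concave function $\zeta$ on $[0,\infty)$ with $\zeta(0)=0$, $\zeta(1)<1$ and $\beta:=\lim_{p\to\infty}\zeta(p)/p>0$. There is a unique $p_0\in(1,2)$ with $\zeta(p_0)=2-p_0$, and we set
\begin{equation}\label{szeta}
s(\zeta):=\zeta(1)-\tfrac12(p_0-1)(1+\zeta(1)).
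\end{equation}
Our first result concerns global solutions on a given probability space.

\begin{theorem}\label{T1}
Let $B$ have regularity $s$, and let $\zeta$ be a profile with
\begin{equation}\label{adm}
\zeta(3)<1,\qquad s(\zeta)<s.
\end{equation}
Then \eqref{eul} has infinitely many mean zero solutions $u\in C(\R,C^\beta)$, adapted to the normal filtration of the increments of $B$, such that for all $p\ge1$
\[
\sup_{t\in\R}\E\Big[\sup_{t\le r\le t+1}\|u(r)\|_{C^\beta}^p+\int_t^{t+1}\|u(r)\|^p_{C^{\zeta(p)/p}}\,\dif r\Big]<\infty.
\]
\end{theorem}

\begin{definition}
A solution is stationary if the law of $(u,B)$ is invariant under all shifts $S_t(u,B)=(u(\cdot+t),B(\cdot+t)-B(t))$. It is ergodic if, moreover, every shift invariant set of trajectories has probability $0$ or $1$.
\end{definition}

\begin{theorem}\label{T2}
Under the assumptions of Theorem~\ref{T1} there are infinitely many ergodic stationary solutions $u\in C(\R,C^\beta)$, with mean zero and distinct laws, such that for all $p\ge1$
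\begin{equation}\label{mom}
\E\sup_{0\le t\le1}\|u(t)\|_{C^\beta}^p<\infty,\qquad \E\|u(0)\|^p_{C^{\zeta(p)/p}}<\infty.
\end{equation}
\end{theorem}

The next result shows that neither condition in \eqref{adm} can be relaxed beyond equality. Part (a) is the Onsager obstruction. Part (b) is the new one.

\begin{theorem}\label{T3}
Let $u$ be any stationary solution, and let $a,\vartheta\in(0,1)$.
\begin{enumerate}
\item[(a)] If $B\not\equiv0$ and $u\in L^3_\loc(\R,C^\vartheta)$ a.s., then $\vartheta\le1/3$.
\item[(b)] Let $B$ have exact regularity $s$. Suppose that $u(0)\in C^a$ and $u\in L^p_\loc(\R,C^\vartheta)$ a.s., where $1<p<2$ and $p\vartheta>2-p$. Then $s\ge a-\frac12(p-1)(1+a)$.
\end{enumerate}
In particular, if $B$ has exact regularity $s$, then \eqref{mom} forces $\zeta(3)\le1$ and $s(\zeta)\le s$.
\end{theorem}

\begin{corollary}\label{Cor}
For $p\ge1$ let $x_p$ be the positive root of $px^2+(p+1)x=1+2s$, and put
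\[
\vartheta_c(p,s):=\min\Big\{\max\Big\{\frac13,\frac1p\Big\},\ \max\Big\{\frac{1+2s}3,x_p\Big\}\Big\}.
\]
If $B$ has regularity $s$ and $0<\vartheta<\vartheta_c(p,s)$, there are infinitely many ergodic stationary solutions with $\E\|u(0)\|_{C^\vartheta}^p<\infty$. If $B$ has exact regularity $s$ and $\vartheta_c(p,s)<\vartheta<1$, no stationary solution has this property. In particular,
\[
\vartheta_c(1,s)=\min\{1,\sqrt{2+2s}-1\},\qquad \vartheta_c(2,s)=\min\Big\{\frac12,\frac{1+2s}3\Big\}.
\]
\end{corollary}

\begin{remark}
For $\zeta(p)=\vartheta p$ we have $s(\zeta)=(3\vartheta-1)/2$. Hence the two main theorems of \cite{LZ24} hold for every $\vartheta<1/3$, with all moments, under an assumption weaker than \eqref{LZ}. By Theorem~\ref{T3}(a), stationary solutions cannot have paths in $C(\R,C^\vartheta)$ with $\vartheta>1/3$. At a fixed time, however, \eqref{LZ} allows a finite first moment for every $\vartheta<\min\{1,\sqrt{2+2\sigma}-1\}$. Unlike \cite{LZ24}, we do not prescribe the mean energy.
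\end{remark}

\begin{remark}
Here is a heuristic for the number $\sqrt2-1$. If $s=0$, the noise at frequency $\lambda$ reaches the size $\lambda^{-\vartheta}$ in time $\lambda^{-2\vartheta}$. To remove it, one needs a stress with time integral $\lambda^{-1-\vartheta}$. A wave of unit amplitude supplies this in time $\lambda^{-1-\vartheta}$. It can be switched on that fast only if its frequency is at least $\lambda^{1+\vartheta}$. Such waves contribute $\lambda^{(1+\vartheta)(\vartheta-1)+2\vartheta}$ to $\E\|u\|_{C^\vartheta}$, which is bounded exactly when $\vartheta\le\sqrt2-1$.
\end{remark}

\begin{remark}
We do not settle the cases of equality in \eqref{adm}, which include paths in $C^{1/3}$. Nor do we determine the critical exponents for moments of order $p<1$.
\end{remark}

\subsection*{Organization of the paper}
Section~\ref{s2} fixes notation. Section~\ref{s3} states the iterative proposition and derives Theorem~\ref{T1}. The scheme is defined in Section~\ref{s4} and estimated in Section~\ref{s5}. Section~\ref{s6} proves the results on stationary solutions. The waves are constructed in Appendix~\ref{sA}.

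\section{Preliminaries}\label{s2}

\subsection{Function spaces}
For an integer $r\ge0$, $\|\cdot\|_r$ is the spatial $C^r$ norm. Fix a smooth radial function with values in $[0,1]$, equal to $1$ for $|\xi|\le1$ and supported in $|\xi|<2$. Its dilation by $\nu$ defines the Fourier multiplier $\Pi_\nu$, and $\Delta_j=\Pi_{2^j}-\Pi_{2^{j-1}}$ for $j\ge0$. The orthogonal projection onto mean zero, divergence-free fields is $\PP$. We write $(\dv Z)^i=\partial_jZ^{ij}$ and use the symmetric inverse divergence
\[
\cR f=\Delta^{-1}\big(\nabla f+\nabla f^T-(\dv f)\Id\big).
\]
It satisfies $\dv\cR f=f$ if $f$ has mean zero, and it is bounded on $C^0$.

An \emph{operator of order zero} is a Fourier multiplier whose symbol is smooth and homogeneous of degree zero away from the origin. Such an operator $T$ is bounded on $L^m$ for $1<m<\infty$. Summing over dyadic blocks also gives
\begin{equation}\label{CZ}
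\|Tf\|_0\le C\big(\log\lambda\,\|f\|_0+\lambda^{-1}\|\nabla f\|_0\big),\qquad\lambda\ge2.
\end{equation}

\begin{lemma}\label{Lpot}
Let $u,v$ be smooth and divergence-free, let $Z$ be a smooth matrix field, and put $w=\PP\dv Z$. Then
\[
\PP(v\cdot\nabla w+w\cdot\nabla u)=\PP\dv(v\cdot\nabla Z+\cL_{v,u}Z).
\]
Here $\cL_{v,u}Z$ is symmetric, and its entries are finite sums of terms $T(\nabla v\,T'Z)$ and $T(\nabla u\,T'Z)$ with $T,T'$ of order zero.
\end{lemma}

\begin{proof}
We have $w=\dv Z'$ with $Z'=Z-(\Delta^{-1}\dv\dv Z)\Id$. Also $w^j=\partial_l\psi^{jl}$ with the antisymmetric field $\psi^{jl}=\Delta^{-1}(\partial_lw^j-\partial_jw^l)$. Therefore
\[
v\cdot\nabla w^i+w\cdot\nabla u^i=\partial_j(v\cdot\nabla Z'^{ij})+\partial_lL^{il},\qquad L^{il}=\psi^{jl}\partial_ju^i-Z'^{ij}\partial_jv^l.
\]
Since $\dv(v\cdot\nabla(Z'-Z))$ is a gradient, we can take $\cL_{v,u}Z=\cR\dv L$.
\end{proof}

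\subsection{Probabilistic elements}
Let $\mathcal W=\sum_ie_i\beta_i$ be a finite sum, with trigonometric polynomials $e_i$ and independent Brownian motions $\beta_i$. Let $t_0\le t_1$ be stopping times with $t_1-t_0\le T$. Let $v$ be an adapted divergence-free field, continuous in time with values in $C^\infty$, and let $X$ be its flow from time $t_0$. The \emph{integral of $\mathcal W$ along $v$} is
\[
Y(t,x)=\sum_i\int_{t_0}^te_i(X(r,x))\,\dif\beta_i(r).
\]
If $\dif f+v\cdot\nabla f\,\dif t=F\,\dif t+\dif\mathcal W$, then, because $X$ has finite variation,
\begin{equation}\label{along}
f(t,X(t,x))=f(t_0,x)+\int_{t_0}^tF(r,X(r,x))\,\dif r+Y(t,x).
\end{equation}
Suppose that $\sup_x\E|\mathcal W(1,x)|^2\le\varsigma^2$. For each $x$ the quadratic variation of $Y(\cdot,x)$ is at most $\varsigma^2T$. The Burkholder--Davis--Gundy inequality, integrated in $x$, yields
\begin{equation}\label{BDG}
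\E\sup_{t_0\le t\le t_1}\|Y(t)\|_{L^m}^n\le C_{m,n}(\varsigma^2T)^{n/2},\qquad 2\le m\le n.
\end{equation}
Finally, if $s<1$, then \eqref{Hs} and Minkowski's inequality give, for $1\le\nu'\le\nu$,
\begin{equation}\label{var}
\E|\nabla\Pi_\nu B(1,x)|^2\le C\nu^{2-2s},\qquad \E|\cR(\Pi_\nu-\Pi_{\nu'})B(1,x)|^2\le C\nu'^{-2-2s}.
\end{equation}

\section{Adaptive convex integration and global solutions}\label{s3}

\subsection{Set-up and iterative proposition}
Given a small $\delta>0$ and a large integer $\lambda_0$, put
\[
\lambda_q=\lceil\lambda_{q-1}^{1+\delta}\rceil,\qquad B_q=\Pi_{\lambda_{q-1}}B\quad(q\ge1),\qquad M=8/\delta.
\]
The letter $c$ denotes constants that depend only on $d$, $\zeta$ and $s$. In particular they are independent of $\delta$ and $p$. We start from the steady shear flow $u_0=(\sin x_2,0,\dots,0)$. The approximation $u_q$ will solve an Euler--Reynolds system on short random intervals, and it may jump between them. Its size is recorded by a random step function $\Gamma_q$.

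\begin{proposition}\label{Pit}
Let $B$ have regularity $s$, and let $\zeta$ be a profile with $\zeta(3)\le1$ and $s(\zeta)<s$. Let $\delta$ be small enough, and then $\lambda_0$ large enough. There exist adapted c\`adl\`ag processes $u_q,\Gamma_q$ and events $\Omega_q$ with the following properties. The field $u_q(t)$ is smooth, divergence-free and of mean zero. The pair $(u_q,\Gamma_q)$ is a function of the increments of $B$ that commutes with integer shifts. Moreover:
\begin{enumerate}
\item[(a)] $\|\nabla u_q\|_0\le\Gamma_q\le\lambda_q^M$ and $\Gamma_q\le\Gamma_{q+1}$. The interval $[0,1)$ splits into intervals of length at least $\lambda_q^{-M-1}$ on which $\Gamma_q$ is constant.
\item[(b)] $\E\int_0^1\Gamma_q^p\,\dif t\le C_p\lambda_q^{p-\zeta(p)+c\delta p}$ for all $p\ge1$.
\item[(c)] For $q\ge2$ and all $A$ we have $\bP(\Omega_q^c)\le C_A\lambda_q^{-A}$. On $\Omega_q$, for $t',t\in[-1,1)$ and smooth divergence-free $\varphi$,
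\begin{equation}\label{incr}
\|u_q(t)-u_{q-1}(t)\|_0\le\lambda_q^{-1+c\delta}\Gamma_q(t),
\end{equation}
\begin{multline}\label{weakerr}
\Big|\langle u_q(t)-u_q(t')-B_q(t)+B_q(t'),\varphi\rangle-\int_{t'}^t\langle u_q\otimes u_q,\nabla\varphi\rangle\,\dif r\Big|\\
\le\lambda_q^{-2+c\delta}\Big(\lambda_q^{1-\beta}+\sup_{[-1,1)}\Gamma_q\Big)^2\|\nabla\varphi\|_0.
\end{multline}
\end{enumerate}
All parameters and constants depend on $B$ only through an upper bound for \eqref{Hs}.
\begin{enumerate}
\item[(d)] If $u_q^\epsilon$ is constructed from $\epsilon B$, $\epsilon\in(0,1]$, then for each $q$ we have $u_q^\epsilon\to u_0$ a.s.\ as $\epsilon\to0$, locally uniformly on $\R\times\T^d$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem~\ref{T1}}\label{s32}
By continuity, $\tilde\zeta=(1+\alpha)\zeta$ is a profile satisfying \eqref{adm} for some $\alpha>0$. Note that $\tilde\zeta(p)/p\ge\zeta(p)/p+\alpha\beta$. Apply Proposition~\ref{Pit} to $\tilde\zeta$, with $\delta$ small compared to $\alpha\beta$.

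For $t\in[0,1)$ and $\vartheta\in(0,1)$, interpolation between (a) and \eqref{incr} gives
\[
\|u_q-u_{q-1}\|_{C^\vartheta}\le C\lambda_q^{\vartheta-1+c\delta}\Gamma_q+C\lambda_q^M\mathbf 1_{\Omega_q^c}.
\]
By (b), these increments are summable in $L^p(\Omega\times[0,1);C^{\zeta(p)/p})$ for every $p\ge1$. By (a), $\sup_{[0,1)}\Gamma_q^p\le\lambda_q^{M+1}\int_0^1\Gamma_q^p$. Using (b) with $p\ge(M+1)/\delta$, and H\"older's inequality for smaller $p$, we get
\begin{equation}\label{supG}
\Big\|\sup_{[0,1)}\Gamma_q\Big\|_{L^p(\Omega)}\le C_p\lambda_q^{1-(1+\alpha)\beta+c\delta},\qquad p\ge1.
\end{equation}
So $\sup_{[0,1)}\|u_q-u_{q-1}\|_{C^\beta}$ is summable in every $L^p(\Omega)$. The same bounds hold on all intervals $[k,k+1)$.

Thus $u_q$ converges a.s., locally uniformly in time, to an adapted c\`adl\`ag process $u$ in $C^\beta$ with the required moments. By \eqref{weakerr}, \eqref{supG} and the Borel--Cantelli lemma, $u$ satisfies the weak formulation. It is then weakly continuous. Being c\`adl\`ag, it is continuous in $C^\beta$.

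It remains to produce infinitely many solutions. Let $u^\epsilon$ be the solution constructed from $\epsilon B$. Our bounds are uniform in $\epsilon\le1$, so (a) and (d) imply $\E\sup_{[0,1]}\|u^\epsilon-u_0\|_0\to0$. For $A\in\mathbb N$ let $\epsilon=A^{-3/2}$, and build $u^\epsilon$ with $A^{1/2}B(\cdot/A)$ in place of $B$. These two processes have the same law. Then $u^{(A)}(t)=Au^\epsilon(At)$ solves \eqref{eul} with the original $B$, has all the stated properties, and satisfies
\begin{equation}\label{many}
\sup_t\E\|u^{(A)}(t)-Au_0\|_0=o(A).
\end{equation}
Hence infinitely many of the $u^{(A)}$ are distinct. \qed

\section{Convex integration scheme}\label{s4}

\subsection{Choice of parameters}
Since $s(\zeta)<1$, we may lower $s$ and assume $s<1$. Put
\[
h_0=\zeta(1),\quad h_1=\zeta'(p_0+),\quad h_2=\zeta'(3+),\quad D=(p_0-1)(1+h_0),\quad \eta=s-s(\zeta),
\]
and $\gamma(p)=p-\zeta(p)$.

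\begin{lemma}\label{Lexp}
We have $\beta\le h_2\le h_1\le h_0$, $h_2\le1/3$, $0<\eta<3/2$ and
\begin{equation}\label{D}
s+D/2=h_0+\eta,\qquad 1-h_0\le D\le1-h_1.
\end{equation}
For all $p\ge1$,
\begin{equation}\label{gam}
\gamma(p)\ge\max\Big\{p(1-h_0),\ (p-1)(1-h_1)+\frac{1+h_1}{1+h_0}D,\ p(1-h_2)+3h_2-1\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
The bounds on the $h_i$ follow from concavity and $\beta\le\zeta'(p+)\le\zeta(p)/p$. The identity in \eqref{D} is \eqref{szeta}. The three inequalities in \eqref{gam} restate
\[
\zeta(p)\le h_0p,\qquad\zeta(p)\le2-p_0+h_1(p-p_0),\qquad\zeta(p)\le1+h_2(p-3).
\]
The first of these, at $p=p_0$, gives $D\ge1-h_0$. The second, at $p=1$, gives $(p_0-1)(1+h_1)\le1-h_0$. Hence $D\le(1-h_0^2)/(1+h_1)\le1-h_1$. Finally $\eta=s+D/2-h_0<3/2$.
\end{proof}

For $q\ge1$ set
\[
\Lambda_q=\frac{\lambda_q}{\lambda_{q-1}},\quad \kappa_q=\Lambda_q^{-\delta},\quad K_q=\Lambda_q^{1-h_2},\quad\rho_q=\Lambda_q^{3h_2-1},\quad\mu_q=\frac{\lambda_{q-1}}{\kappa_q},\quad\nu_q=\frac{\mu_q}{\kappa_q},
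\]
and $\varepsilon_q=\lambda_q^{-1-h_0-\eta/2}$. When the level $q$ is fixed we often omit the index. We have
\begin{equation}\label{par}
\lambda_q^{\delta/2}\le\Lambda_q\le\lambda_q^\delta,\qquad\Lambda_q\le\Lambda_{q+1}\le2\Lambda_q^{1+\delta},\qquad\prod_{k\le q}\kappa_k^{-1}\le\lambda_q^\delta.
\end{equation}
We take $\delta$ small compared to $\eta$, $h_2$ and $1/d$. In pathwise estimates, the constants $C,C_r$ may depend on $\delta$, but not on $q$, $\lambda_0$ or the sample. Any finite number of them is absorbed by a small power of $\kappa$ once $\lambda_0$ is large. Fix $m\ge4d/\delta^2$, so that $\lambda^{d/m}\le\kappa^{-1/2}$.

Call $f$ \emph{tame} if $\|\nabla^rf\|_0\le C_r\lambda^{2M}\mu^r$ for all $r$. Then $\|(1-\Pi_\nu)f\|_r\le C_r\lambda^{-5}$, because each further derivative gains a factor $\mu/\nu=\kappa$. Bernstein's inequalities therefore give, for tame $f$,
\begin{equation}\label{tame}
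\|\nabla^rf\|_0\le C_r\nu^r(\|f\|_0+\lambda^{-5}),\qquad\|f\|_0\le C\kappa^{-1/2}\|f\|_{L^m}+C\lambda^{-5}.
\end{equation}

\subsection{Cells and classical solutions}
At level $q$, each $[k,k+1)$ is divided into finitely many half-open intervals, called \emph{cells}. A cell is either a single \emph{rest phase}, or a \emph{wave phase} followed by a rest phase. The function $\Gamma_q$ is constant on each phase. The first half of each wave phase contains finitely many intervals, called \emph{ramps}, and $E_q$ is the union of all ramps. The phases, the ramps and the values of $\Gamma_q$ in a cell are known at its initial time. At level $0$ the cells are the rest phases $[k,k+1)$, and $\Gamma_0=\lambda_0$.

Define
\[
g_q=\max\{\Gamma_{q-1},\lambda_q^{1-h_0}\},\qquad\tau_q^*=\min\{\lambda_q^{-D},\kappa_q^4/g_q\}.
\]
We maintain the following properties for every path of the noise:
\begin{gather}
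\|\nabla u_q\|_0\le\Gamma_q\le\lambda_q^M,\qquad\|\nabla^ru_q\|_0\le C_r\lambda_q^{M+d+r},\label{I1}\\
\text{each phase has length at least }\tau^*_{q+1},\qquad \Gamma_q\ge\lambda_{q+1}^{1-h_1}\text{ on wave phases}.\label{I2}
\end{gather}
They hold at level $0$. Suppose that level $q-1$ has been constructed. By \eqref{I1}, $u_{q-1}$ is tame and
\begin{equation}\label{moll}
\|(1-\Pi_\mu)u_{q-1}\|_0\le C\lambda^{-5}.
\end{equation}

Divide each phase of level $q-1$ into the least number of equal intervals of length at most $\tau_q^*$. These are the cells $J=[t_J,t_J+\tau)$ of level $q$. We write $g$ for the value of $g_q$ on $J$, and $J^-$ for the preceding cell. By \eqref{I2} and \eqref{D},
\begin{equation}\label{tau}
\tau_q^*/2\le\tau\le\tau_q^*,\qquad\text{and}\qquad\tau_q^*=\kappa^4/\Gamma_{q-1}\ \text{ on wave phases of level }q-1.
\end{equation}
On $J$, let $v=v_J$ be the classical solution of
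\[
\dif v+\PP(v\cdot\nabla v)\,\dif t=\dif B_q,\qquad v(t_J)=\Pi_\mu u_{q-1}(t_J).
\]
Put $z=B_q-B_q(t_J)$. Let $\mathfrak t_J$ be the first time in $J$ at which $\|\nabla v\|_0\ge g/\kappa$ or $\|\nabla z\|_0\ge g$. If there is such a time, we say that $J$ \emph{fails}, and we keep $v$ constant after $\mathfrak t_J$. Otherwise $\mathfrak t_J=\infty$.

The field $z$ is a trigonometric polynomial of degree at most $\mu$. Hence $\tilde v=v-z$ is constructed path by path by the usual energy method \cite[Chapter 3]{MB02}. Before $\mathfrak t_J$ we have $\|v\|_1\le Cg/\kappa$ and $\|z\|_{r+1}\le C_rg\mu^r$. The standard commutator and product estimates give
\[
\frac{\dif}{\dif t}\|\tilde v\|_{H^r}\le C_r\frac g\kappa\big(\|\tilde v\|_{H^r}+g\mu^r\big).
\]
Initially $\|\tilde v\|_{H^r}\le C_rg\mu^r$, and $\tau g/\kappa\le\kappa^3$. So $v$ does not blow up before $\mathfrak t_J$, and $\|\nabla^rv\|_0\le C_rg\mu^{r+d}$. In particular $v$ and $\nabla v$ are tame. By \eqref{tame},
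\begin{equation}\label{vb}
\|\nabla^{r+1}v\|_0\le C_r\kappa^{-1}g\nu^r.
\end{equation}
Only the first bound in \eqref{I1} was used here, so the constants $C_r$ do not grow with $q$.

\subsection{Perturbation of the velocity}
The following deterministic statement is proved in Appendix~\ref{sA}. It steers a small perturbation of $v$ to zero. The error is negligible except on a fraction of order $\rho$ of the time.

\begin{proposition}\label{Pwave}
Given $N\in\mathbb N$ and constants $C'_r$, there are $\kappa_*>0$, $n_*\in\mathbb N$ and constants $C_r$ with the following property. Let $\kappa\le\kappa_*$, $\lambda\in\mathbb N$, $U,\ell>0$, $\rho\in(0,1]$ and
\[
1\le\nu\le\kappa\lambda,\qquad\lambda\le\kappa^{-N},\qquad U\nu\ell\le\kappa.
\]
Let $v\in C([0,\ell],C^\infty)$ be divergence-free with mean zero, and let $Z_0$ be a symmetric matrix field. Assume that, for all $r\ge0$,
\[
\|\nabla^{r+1}v\|_0\le C_r'\kappa\ell^{-1}\nu^r,\qquad\|\nabla^rZ_0\|_0\le C_r'U^2\ell\nu^r.
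\]
Then there are spatially smooth fields $w=\PP w$ and $R$, with $w$ continuous in time, such that $w(0)=\PP\dv Z_0$, $w(\ell)=0$ and
\begin{gather*}
\partial_tw+\PP\dv(v\otimes w+w\otimes v+w\otimes w)=\PP\dv R,\\
\|\nabla^rw\|_0\le C_rU\lambda^r,\qquad\|R(t)\|_0\le\frac{U}{\kappa\lambda\rho\ell}\mathbf 1_E(t)+\frac{\kappa^N}{\ell^2}.
\end{gather*}
The set $E\subset[0,\ell/2]$ is independent of $v$ and $Z_0$, and consists of $n_*$ intervals of length at most $\rho\ell$. The field $w(t)$ depends measurably on the parameters, on $Z_0$ and on $v|_{[0,t]}$.
\end{proposition}

We now decide where to use it. The \emph{mismatch} of a cell $J$ and its size are
\[
f_J=v_{J^-}(t_J)\mathbf 1_{\{J^-\text{ does not fail}\}}-v_J(t_J),\qquad\fm_J=\|\cR f_J\|_0.
\]
Put $\ell_J^*=K^2/(\lambda^2\fm_J)\in(0,\infty]$. Call $J$ \emph{flagged} if $J^-$ meets $E_{q-1}$. Call $J$ \emph{active} if it is flagged or if
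\begin{equation}\label{rule}
\ell_J^*\le\min\{\tau/2,\lambda^{h_1-1}\}.
\end{equation}
An inactive cell is a rest phase. An active cell begins with a wave phase of length $\ell=\min\{\ell_J^*,\tau/2\}$. We set
\begin{equation}\label{Gam}
\Gamma_q=\frac K{\kappa\ell}\ \text{ on wave phases},\qquad\Gamma_q=\frac g\kappa\ \text{ on rest phases}.
\end{equation}
By \eqref{tau} and \eqref{Gam}, a wave phase of level $q-1$ contains at least $K_{q-1}$ cells of level $q$. Its ramps lie in its first half. Hence a flagged cell lies in the same wave phase as its predecessor.

On the wave phase of $J$ we apply Proposition~\ref{Pwave}, shifted in time, with
\[
v=v_J,\qquad Z_0=\cR f_J,\qquad U=K/(\lambda\ell).
\]
We choose $N=N(\delta)$ so that $\kappa^N\le\lambda^{-2M-4}$. Let us check the hypotheses. We have $\nu/\lambda=\Lambda^{-1}\kappa^{-2}\le\kappa$ and $U\nu\ell=\Lambda^{-h_2}\kappa^{-2}\le\kappa$. The bound on $v$ follows from \eqref{vb} and $\ell g\le\kappa^4$. The bound on the tame field $Z_0$ follows from \eqref{tame} and $U^2\ell\ge\max\{\fm_J,\lambda^{-2}\}$.

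This defines $w$, $R_q=R$ and the ramps $E$ on the wave phase. On rest phases we put $w=0$ and $R_q=0$. Finally, for $t\in J$,
\[
u_q(t)=\big(v_J(t)+w(t)\big)\mathbf 1_{\{t<\mathfrak t_J\}}.
\]
Thus $u_q$ is continuous at $t_J$ if $J$ is active, and jumps by $-f_J$ otherwise. Such a jump is left to the higher levels.

The fields $v_J$ depend only on level $q-1$ and on the noise. So level $q$ is well defined on all of $\R$, is adapted, and commutes with integer shifts. The successive endpoints of the cells after a given integer are stopping times.

\subsection{Pathwise bounds and the Reynolds stress}
We verify \eqref{I1} and \eqref{I2}. On a wave phase, $\|\nabla u_q\|_0\le g/\kappa+CK/\ell\le\Gamma_q$. On both kinds of phase, $\Gamma_q\ge g/\kappa\ge\Gamma_{q-1}$. Since $g\le\lambda_{q-1}^M$, we have $\fm_J\le C\kappa^{-1}\lambda_{q-1}^M$ and $\ell^{-1}\le\lambda^3\lambda_{q-1}^M$. Hence $\Gamma_q\le\lambda^4\lambda_{q-1}^M\le\lambda^M$ by \eqref{par}. The higher derivatives of $v$ and $w$ were bounded above. This proves \eqref{I1}.

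A wave phase has length $\ell\ge1/\Gamma_q$. A rest phase has length at least $\tau_q^*/4$. Both exceed $\tau_{q+1}^*$ and $\lambda^{-M-1}$. Every active cell has $\ell\le\lambda^{h_1-1}$. For unflagged cells this is \eqref{rule}, and for flagged cells it follows from $\ell\le1/\Gamma_{q-1}$ and \eqref{I2}. On wave phases we thus get, using \eqref{par},
\[
\Gamma_q\ge\Lambda_q^{1-h_2+\delta}\lambda_q^{1-h_1}\ge\lambda_{q+1}^{1-h_1}.
\]
This proves \eqref{I2} and Proposition~\ref{Pit}(a).

On a cell that does not fail,
\begin{equation}\label{ER}
\dif u_q+\PP\dv(u_q\otimes u_q)\,\dif t=\PP\dv R_q\,\dif t+\dif B_q.
\end{equation}
Since $K\rho=\Lambda^{2h_2}$, Proposition~\ref{Pwave} and \eqref{Gam} give
\begin{equation}\label{Rb}
\|R_q\|_0\le\Lambda_q^{-2h_2}\lambda_q^{-2}\Gamma_q^2\,\mathbf 1_{E_q}+\lambda_q^{-4}.
\end{equation}
We also record two consequences of \eqref{tau}, \eqref{rule} and $D\le1-h_1$. For $t\in J$,
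\begin{equation}\label{small}
\begin{gathered}
\tau^{-1}\le\lambda_q^{c\delta}\max\{\lambda_q^D,\Gamma_q(t)\},\\
\fm_J\le\lambda_q^{-2+c\delta}\max\{\lambda_q^{1-h_1},\Gamma_q(t)\}\quad\text{if $J$ is inactive}.
\end{gathered}
\end{equation}

\section{Inductive estimates and proof of Proposition~\ref{Pit}}\label{s5}

\subsection{Estimates for the noise}
For $q\ge2$ and a cell $J$ of level $q$, let $Y_J$ be the integral of $\cR(B_{q-1}-B_q)$ along $v_J$. Let $\Omega_q$ be the event that no cell of level $q-1$ or $q$ in $[-1,1)$ fails, and that
\begin{equation}\label{YJ}
\sup_J\|Y_J\|_{L^m}\le\lambda^{-1-h_0-3\eta/4}
\end{equation}
for all cells $J\subset[-1,1)$ of level $q$.

\begin{lemma}\label{Lprob}
$\bP(\Omega_q^c)\le C_A\lambda_q^{-A}$ for every $A$.
\end{lemma}

\begin{proof}
There are at most $2\lambda^{M+1}$ cells of level $q$ in $[-1,1)$. So it suffices to treat the $i$-th cell, for fixed $i$. Its length is at most $\lambda^{-D}$. By \eqref{BDG}, \eqref{var} and \eqref{D}, the left side of \eqref{YJ} has $L^n(\Omega)$ norm at most $C_n\lambda^{-1-h_0-\eta+c\delta}$ for all $n$. Markov's inequality takes care of \eqref{YJ}.

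Now let $q\ge1$, and let $Y$ be the integral of $\nabla B_q$ along $v$. In the same way, outside an event of probability $C_A\lambda^{-A}$,
\[
\sup_J\big(\|Y\|_{L^m}+\|\nabla z\|_{L^m}\big)\le\lambda^{1-h_0-\eta/2}\le\kappa g.
\]
We show that $J$ then does not fail. Bernstein's inequality gives $\|\nabla z\|_0<g$. Up to $\mathfrak t_J$,
\[
\dif\nabla v+v\cdot\nabla\nabla v\,\dif t=\big(\nabla^2\Delta^{-1}\mathrm{tr}(\nabla v)^2-(\nabla v)^2\big)\dif t+\dif\nabla B_q.
\]
The flow preserves volume, so \eqref{along} gives
\[
\|\nabla v(t)\|_{L^m}\le Cg+C\frac g\kappa\int_{t_J}^t\|\nabla v\|_{L^m}\,\dif r.
\]
Hence $\|\nabla v\|_{L^m}\le Cg$. By \eqref{tame}, $\|\nabla v\|_0\le C\kappa^{-1/2}g<g/\kappa$.
\end{proof}

\subsection{Estimates for the velocity and the jumps}

\begin{lemma}\label{Lmis}
On $\Omega_q$, on every cell $J\subset[-1,1)$ of level $q$,
\[
\|\cR(u_{q-1}-v_J)\|_0\le\tfrac12\varepsilon_q+\Lambda_{q-1}^{-2h_2}\lambda_{q-1}^{-2}\Gamma_{q-1}\mathbf 1_{\{J\cap E_{q-1}\ne\emptyset\}}.
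\]
\end{lemma}

\begin{proof}
Write $u=u_{q-1}$. By \eqref{ER}, the difference $f=u-v$ solves
\[
\dif f+\PP(v\cdot\nabla f+f\cdot\nabla u)\,\dif t=\PP\dv R_{q-1}\,\dif t+\dif(B_{q-1}-B_q).
\]
Let $Z$ solve
\[
\dif Z+(v\cdot\nabla Z+\cL_{v,u}Z)\,\dif t=R_{q-1}\,\dif t+\dif\cR(B_{q-1}-B_q),\qquad Z(t_J)=\cR f(t_J).
\]
After subtracting the noise, this is a transport equation with a linear perturbation that is bounded on every $H^r$. So it has a spatially smooth solution. By Lemma~\ref{Lpot}, $\PP\dv Z$ solves the same linear problem as $f$. The $L^2$ energy estimate shows that $f=\PP\dv Z$.

We have $\|\cL_{v,u}Z\|_{L^m}\le C\kappa^{-1}g\|Z\|_{L^m}$. By \eqref{along}, \eqref{moll} and Gronwall's inequality,
\[
\|\cR f\|_{L^m}\le C\|Z\|_{L^m}\le C\Big(\lambda^{-5}+\tau\sup_J\|R_{q-1}\|_0+\sup_J\|Y_J\|_{L^m}\Big).
\]
The field $\cR f$ is tame. Now use \eqref{tame}, \eqref{Rb}, \eqref{YJ}, together with $\tau\Gamma_{q-1}\le\kappa^4$ and $\varepsilon_q\ge\lambda^{-3}$.
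\end{proof}

We can now prove Proposition~\ref{Pit}(c). By \eqref{tame} and Lemma~\ref{Lmis},
\[
\|u_{q-1}-v_J\|_0\le\lambda(\varepsilon_q+\lambda_{q-1}^{-2}\Gamma_{q-1}).
\]
Also $\|w\|_0\le CU\le\Gamma_q/\lambda$. Since $\Gamma_q\ge\max\{\Gamma_{q-1},\lambda^{1-h_0}\}$, this gives \eqref{incr}. By \eqref{ER}, the left side of \eqref{weakerr} is at most
\[
C\|\nabla\varphi\|_0\Big(\int_{-1}^1\|R_q\|_0\,\dif t+\sum_{J\subset[-1,1)\text{ inactive}}\fm_J\Big).
\]
The integral is controlled by \eqref{Rb}. The number and the size of the terms in the sum are controlled by \eqref{small}. Since $D\le1-h_1\le1-\beta$, we obtain \eqref{weakerr}.

We also need to compare jumps at consecutive levels. On $\Omega_q$, for $J\subset[0,1)$ and $t=t_J$,
\[
f_J=\big(v_{J^-}(t)-u_{q-1}(t-)\big)+\big(u_{q-1}(t-)-u_{q-1}(t)\big)+(1-\Pi_\mu)u_{q-1}(t).
\]
The middle term is $f_{J'}$ if an inactive cell $J'$ of level $q-1$ starts at $t$. Otherwise it vanishes, and we put $\fm_{J'}=0$. Lemma~\ref{Lmis} and \eqref{moll} yield
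\begin{align}
\fm_J&\le\varepsilon_q+\Lambda_{q-1}^{-2h_2}\lambda_{q-1}^{-2}\Gamma_{q-1}(t_J)&&\text{if $J$ is flagged},\label{mflag}\\
\fm_J&\le\varepsilon_q+\fm_{J'}&&\text{if $J$ is not flagged}.\label{mchain}
\end{align}

\subsection{Moment estimates}
Put $\xi=(1+h_1)/(1+h_0+\eta/2)\in(1/3,1)$. Let $q$ be large, and let $j<q$ be the largest level with $\lambda_j\le\lambda_q^\xi$.

\begin{lemma}\label{Lrec}
On $\Omega_{j+1}\cap\dots\cap\Omega_q$, for all $p\ge1$,
\[
\int_0^1\Gamma_q^p\le\Lambda^{\gamma(p)+c\delta p}\int_0^1\Gamma_{q-1}^p+\lambda^{c\delta p}\Big(\lambda^{\gamma(p)}+\int_0^1\Gamma_j^p+\lambda^{(p-1)(1-h_1)}\int_0^1\Gamma_j\Big).
\]
\end{lemma}

\begin{proof}
There are three contributions, one for each term in \eqref{gam}.

\emph{Rest phases.} Here $\Gamma_q^p\le\kappa^{-p}(\Gamma_{q-1}^p+\lambda^{p(1-h_0)})$, and $p(1-h_0)\le\gamma(p)$.

\emph{Wave phases of flagged cells.} A flagged cell lies in a wave phase of level $q-1$, say of length $\ell'$. There $\Gamma_{q-1}\ge\lambda^{1-h_0}$. By \eqref{mflag} and \eqref{par},
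\[
\frac1{\ell_J^*}=\frac{\lambda^2\fm_J}{K^2}\le\lambda^{1-h_0}+\Big(\frac{\Lambda_q}{\Lambda_{q-1}}\Big)^{2h_2}\Gamma_{q-1}\le\frac{2\Gamma_{q-1}}\kappa.
\]
With \eqref{tau} this gives $\ell^{-1}\le4\kappa^{-4}\Gamma_{q-1}$, and so $\Gamma_q\le\kappa^{-6}K\Gamma_{q-1}$. Moreover $\tau\le\ell'/K_{q-1}\le\rho_{q-1}\ell'$. The flagged cells in this phase therefore have total length at most
\[
n_*(\rho_{q-1}\ell'+2\tau)\le3n_*\rho_{q-1}\ell'\le\kappa^{-2}\rho_q\ell'.
\]
Altogether, flagged cells contribute at most $\kappa^{-8p}\rho_qK^p\int_0^1\Gamma_{q-1}^p$. By \eqref{gam}, $\rho_qK^p\le\Lambda^{\gamma(p)}$.

\emph{Wave phases of unflagged cells.} Let $J$ be active and unflagged, and put $t=t_J$. We claim that an inactive cell of each of the levels $j,\dots,q-1$ starts at $t$. Suppose not. Inactive cells are unflagged, so we can iterate \eqref{mchain} downwards, and the iteration stops at a level above $j$. It gives
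\[
\fm_J\le\sum_{k=j+1}^q\varepsilon_k\le2\varepsilon_{j+1}\le2\lambda^{-1-h_1}.
\]
But \eqref{rule} requires $\fm_J\ge K^2\lambda^{-1-h_1}$. This proves the claim.

By the claim, \eqref{Gam} and \eqref{par}, we have $\Gamma_{q-1}(t)\le\lambda^\delta\max\{\Gamma_j(t),\lambda^{1-h_0}\}$. Apply \eqref{mchain} once, and apply \eqref{small} to the inactive cell $J'$. We find
\[
\ell^{-1}=\lambda^2\fm_J/K^2\le\lambda^{c\delta}\max\{\Gamma_j(t),\lambda^{1-h_1}\}.
\]
Since $p\ge1$, the wave phase of $J$ contributes
\[
\ell\,\Gamma_q(t)^p=(K/\kappa)^p\ell^{1-p}\le\lambda^{c\delta p}\max\{\Gamma_j(t),\lambda^{1-h_1}\}^{p-1}.
\]
Let $I$ be the inactive cell of level $j$ that starts at $t$. The function $\Gamma_j$ is constant on $I$, and \eqref{small} gives $1\le\lambda^{c\delta}\int_I\max\{\lambda_j^D,\Gamma_j\}$. If $\Gamma_j(t)\ge\lambda^{1-h_1}$, then $\Gamma_j(t)\ge\lambda_j^D$, and the contribution is at most $\lambda^{c\delta p}\int_I\Gamma_j^p$. Otherwise it is at most
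\[
\lambda^{c\delta p+(p-1)(1-h_1)}\int_I(\lambda_j^D+\Gamma_j).
\]
Different cells $J$ give different cells $I$, so we can sum. Finally, \eqref{gam} and $\lambda_j\le\lambda^\xi$ give
\begin{equation}\label{key}
\lambda^{(p-1)(1-h_1)}\lambda_j^D\le\lambda^{\gamma(p)},
\end{equation}
which completes the proof.
\end{proof}

\subsection{Conclusion of the proof}
Let $G_q(p)=\E\int_0^1\Gamma_q^p$. We have $\lambda_j\ge\lambda_q^{1/4}$ and $\Gamma_q\le\lambda_q^M$. By Lemma~\ref{Lprob}, the complement of the event in Lemma~\ref{Lrec} contributes at most $1$ to $G_q(p)$ for large $q$.

Let $c$ be the constant of Lemma~\ref{Lrec}, and put $c_1=(c+1)/(1-\xi)$. We prove by induction on $q$ that
\begin{equation}\label{Gq}
G_q(p)\le C_p\lambda_q^{\gamma(p)+c_1\delta p},
\end{equation}
first for $p=1$ and then for each $p>1$. Take expectations in Lemma~\ref{Lrec}, and divide by the right side of \eqref{Gq}. The first term is at most $\Lambda^{-\delta p}$. The terms with $\lambda^{\gamma(p)}$ and $G_j(p)$ are at most $\lambda^{-\delta p}$. For $p=1$ the last term equals the term with $G_j(p)$. For $p>1$ we use the case $p=1$ and $\gamma(1)\le D$, which give $G_j(1)\le C_1\lambda_j^D\lambda^{\xi c_1\delta}$. By \eqref{key}, the last term is then at most $C_1\lambda^{-\delta p}$.

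The induction therefore closes for all $q$ beyond some $q(p)$, whatever the value of $C_p\ge1$. The earlier levels are covered by $\Gamma_q\le\lambda_q^M$ and the choice of $C_p$. This proves (b).

For (d) we show by induction that, on each bounded time interval, no cell of level $q$ is active or fails for small $\epsilon$, and $u_q^\epsilon\to u_0$ in every $C^r$. Assume this at level $q-1$. For small $\epsilon$, the cells of level $q$ are then unflagged and independent of $\epsilon$. Since $u_0=\Pi_\mu u_0$ is a steady solution, continuous dependence gives $v_J\to u_0$ in every $C^r$. So $J$ does not fail, $\fm_J\to0$, and $J$ is inactive. \qed

\section{Stationary solutions and their maximal regularity}\label{s6}

\subsection{Proof of Theorem~\ref{T2}}
Let $u=u^{(A)}$ be one of the solutions of Section~\ref{s32}. The pair $(u,B)$ is a shift equivariant function of the i.i.d.\ increments of $B$ on the intervals $[k,k+1]$. Its law is therefore invariant and ergodic under $S_1$.

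Let $\Theta$ be an independent uniform variable on $[0,1)$. Then $(\tilde u,\tilde B)=S_\Theta(u,B)$ is a solution for the augmentation of $\sigma(\Theta)\vee\mathcal F_{t+\Theta}$. Its law is the average of the laws of $S_t(u,B)$ over one period, so it is stationary. A shift invariant set has the same probability for $(\tilde u,\tilde B)$ as for $(u,B)$, so it is ergodic. The bounds \eqref{mom} follow from Theorem~\ref{T1}. By \eqref{many}, we obtain infinitely many different laws. \qed

\subsection{Proof of Theorem~\ref{T3}(a)}
Suppose that $\vartheta>1/3$. Put
\[
e_\nu=\|\Pi_\nu u\|_{L^2}^2,\qquad\mathsf T_\nu=\E\|\Pi_\nu B(1)\|_{L^2}^2,\qquad F_\nu=\langle\Pi_\nu(u\otimes u),\nabla\Pi_\nu u\rangle.
\]
Then $\liminf_{\nu\to\infty}\mathsf T_\nu>0$. The commutator estimate of \cite{CET94} states that $|F_\nu|\le C\nu^{1-3\vartheta}\|u\|_{C^\vartheta}^3$. By It\^o's formula,
\[
\dif e_\nu=(2F_\nu+\mathsf T_\nu)\,\dif t+\dif\mathcal M_\nu,\qquad\dif\langle\mathcal M_\nu\rangle\le4e_\nu\mathsf T_\nu\,\dif t,
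\]
where $\mathcal M_\nu$ is a local martingale.

Choose $L$ with $\bP(\|u(0)\|_{L^2}^2\le L)\ge1/2$. Choose a smooth $f$ on $[0,\infty)$ such that $f'$ is compactly supported, $0\le f'\le1$, $f'=1$ on $[0,L]$ and $|xf''(x)|\le1/16$. Apply It\^o's formula to $f(e_\nu)$. It shows that the variables
\[
\frac2{\mathsf T_\nu}\int_0^1f'(e_\nu)F_\nu\,\dif t
\]
are bounded in $L^2(\Omega)$ as $\nu\to\infty$. By stationarity, their expectations are at most $-1/2+1/8$. But they tend to zero almost surely, which is a contradiction. \qed

\subsection{Proof of Theorem~\ref{T3}(b)}
Suppose that $2(a-s)>(p-1)(1+a)$. Then $|s|<1$. Choose $b>0$ slightly smaller than $2(a-s)$, so that $b>(p-1)(1+s+b/2)$. For a large dyadic $\lambda=2^j$ put
\[
T=1/\lceil\lambda^b\rceil,\qquad I_*=\lambda^{-1-s}T^{1/2}.
\]
There is $\alpha>0$, independent of $j$, such that
\begin{equation}\label{choice}
\lambda^{-1-a}\le\lambda^{-\alpha}I_*,\qquad T\le\lambda^{-\alpha}I_*^{p-1}.
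\end{equation}
Choose $\epsilon>0$ with $(1+2\epsilon)(2-p)<p\vartheta$, and choose $m\ge\max\{2,d/\epsilon\}$. Let
\[
\omega_k(t)=\sup_{|y|\le2^{-k}}\|u(t,\cdot+y)-u(t)\|_0,\qquad I=\int_0^T\omega_j^2\,\dif t<\infty.
\]
We show that, with high probability, $I$ is too small for the nonlinearity to offset the noise at frequency $\lambda$.

\emph{Step 1: the equation for a block.} As in \cite{Ise13}, we follow $\Delta_ku$ along the coarse flow $V_k=\Pi_{2^k}u$:
\[
\dif\Delta_ku+V_k\cdot\nabla\Delta_ku\,\dif t=F_k\,\dif t+\dif\Delta_kB.
\]
Here $F_k(x)$ is the value at $x$ of $-\Delta_k\PP\dv((u-V)\otimes(u-V))$, where $V$ is the constant vector $V_k(x)$. The operator $\Delta_k\PP\dv$ has a rescaled Schwartz kernel, and $|u(x-y)-V_k(x)|\le C(1+2^k|y|)\omega_k$. Hence
\begin{equation}\label{Fk}
\|F_k\|_0\le C2^k\omega_k^2.
\end{equation}
Let $Y_k$ be the integral of $\Delta_kB$ along $V_k$, starting at time $0$.

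\emph{Step 2: an event of positive probability.} The flow preserves volume. So the $L^2$-valued martingale $Y_j$ has the deterministic quadratic variation $t\,\E\|\Delta_jB(1)\|_{L^2}^2$. By the Burkholder--Davis--Gundy and Paley--Zygmund inequalities,
\begin{equation}\label{PZ}
\|Y_j(T)\|_{L^2}^2\ge\tfrac12T\,\E\|\Delta_jB(1)\|_{L^2}^2
\end{equation}
with probability at least a universal constant $c_0>0$.

Next, there is $L$, independent of $j$, such that with probability greater than $1-c_0$
\begin{equation}\label{good}
\begin{gathered}
\|u(0)\|_{C^a}+\|u(T)\|_{C^a}\le L,\qquad\int_0^T\|u\|_{C^\vartheta}^p\,\dif t\le LT,\\
\sup_{[0,T]}\|Y_k\|_{L^m}\le L2^{k(\epsilon-s)}T^{1/2}\quad\text{for all }k\ge0.
\end{gathered}
\end{equation}
The first bound follows from stationarity. The third follows from \eqref{BDG} and a union bound. For the second, split $[0,1]$ into $1/T$ intervals. By stationarity, the bound fails with probability at most $\E\min\{1,L^{-1}\int_0^1\|u\|^p_{C^\vartheta}\}$, which tends to $0$ as $L\to\infty$.

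Fix a sample for which \eqref{PZ} and \eqref{good} hold. From now on constants may depend on $L$.

\emph{Step 3: a closed inequality for $I$.} Put $n_k=\min\{1,2^{k-j}\}$ and $N_k=\max\{2^k,\lambda\}$. Then
\[
\omega_k\le n_k^{-1}\omega_j,\qquad\omega_j\le C\sum_kn_k\|\Delta_ku\|_0.
\]
Moreover $n_k2^{-ka}\le N_kI_*$ and $n_k2^{-ks}T^{1/2}\le N_kI_*$. Take $L^m$ norms in \eqref{along}, and use \eqref{Fk}, \eqref{good} and Bernstein's inequality. This gives
\[
n_k\sup_{[0,T]}\|\Delta_ku\|_0\le CN_k^{1+2\epsilon}(I+I_*).
\]
Interpolating with the second bound in \eqref{good}, we get
\[
\int_0^Tn_k^2\|\Delta_ku\|_0^2\,\dif t\le CT(I+I_*)^{2-p}N_k^{(1+2\epsilon)(2-p)}(n_k2^{-k\vartheta})^p.
\]
The product of the last two factors is at most $1$ for $k=j$, and it decays geometrically in $|k-j|$. By Minkowski's inequality and \eqref{choice},
\[
I\le CT(I+I_*)^{2-p}\le C\lambda^{-\alpha}I_*^{p-1}(I+I_*)^{2-p}\le C\lambda^{-\alpha}(I+I_*).
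\]
Hence $I\le C\lambda^{-\alpha}I_*$ for large $j$.

\emph{Step 4: conclusion.} Use \eqref{along} once more, with $k=j$. It gives
\[
\|Y_j(T)\|_{L^2}\le C(\lambda^{-a}+\lambda I)\le C\lambda^{-s-\alpha}T^{1/2}.
\]
By \eqref{PZ}, $\E\|\Delta_jB(1)\|_{L^2}^2\le C4^{-j(s+\alpha)}$ for all large $j$. This contradicts exact regularity and proves (b).

For the last assertion of the theorem, apply (a) with $\vartheta=\zeta(3)/3$. Then apply (b) with $a=\zeta(1)$ and $\vartheta=\zeta(p)/p$, and let $p\downarrow p_0$. \qed

\subsection{Proof of Corollary~\ref{Cor}}
Let $\vartheta\in(0,1)$ and $\zeta_0(r)=\vartheta\min\{r,p\}$. The solution of $\zeta_0(p_0)=2-p_0$ is $p_0=\max\{2/(1+\vartheta),2-p\vartheta\}$. Formula \eqref{szeta} becomes
\[
s(\zeta_0)=\tfrac12\min\{3\vartheta-1,\ p\vartheta^2+(p+1)\vartheta-1\}.
\]
Thus $\vartheta<\vartheta_c(p,s)$ means that $\zeta_0(3)<1$ and $s(\zeta_0)<s$. In that case the profile $\min\{\vartheta r,\vartheta p+\beta(r-p)\}$ satisfies \eqref{adm} for small $\beta>0$, and Theorem~\ref{T2} applies.

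Conversely, let $u$ be stationary with $\E\|u(0)\|_{C^\vartheta}^p<\infty$. Then $u\in L^p_\loc(\R,C^\vartheta)$ a.s. Since $u$ is locally bounded, interpolation gives $u\in L^r_\loc(\R,C^{\zeta_0(r)/r})$ for all $r\ge1$. Theorem~\ref{T3}(a) gives $\zeta_0(3)\le1$. Theorem~\ref{T3}(b), with $a=\vartheta$ and $r\downarrow p_0$, gives $s(\zeta_0)\le s$. Hence $\vartheta\le\vartheta_c(p,s)$. \qed

\appendix
\section{Proof of Proposition~\ref{Pwave}}\label{sA}

\emph{Step 1: rescaling.} Multiply lengths by $\nu$, times by $\ell^{-1}$ and velocities by $\nu\ell$. The torus now has side $2\pi\nu$, and the time interval is $[0,1]$. Put
\[
a=U\nu\ell\le\kappa,\qquad\epsilon=\nu/\lambda\le\kappa,\qquad D_t=\partial_t+v\cdot\nabla_x.
\]
Write $f=O(b)$ if $\|f(t)\|_r\le C_rb$ for all $r$ and $t$. The hypotheses become $\nabla v=O(\kappa)$ and $Z_0=O(a^2)$. We must achieve
\begin{equation}\label{goal}
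\|\nabla^rw\|_0\le C_ra\epsilon^{-r},\qquad\|R\|_0\le\frac{a\epsilon}{\kappa\rho}\mathbf 1_E+\kappa^N.
\end{equation}
By \eqref{CZ}, operators of order zero satisfy
\begin{equation}\label{CZ2}
\|Tf\|_0\le C\log\lambda\,(\|f\|_0+\epsilon\|\nabla f\|_0),
\end{equation}
and $\log^2\lambda\le\kappa^{-1/2}$ if $\kappa_*$ is small. The quantities $\epsilon^{-1}$ and $\|v\|_0$ are at most $C\lambda$. So are the norms of $\cR\PP$ and $\nabla\Delta^{-1}$ on $C^0$. We also use the transport estimate
\begin{equation}\label{tr}
\|f(t)\|_r\le C_r\Big(\|f(t_0)\|_r+\int_{t_0}^t\|D_tf\|_r\Big),
\end{equation}
which follows from the Leibniz rule and Gronwall's inequality.

Let $n$ be a large integer, to be fixed in terms of $N$. We call $f$ \emph{negligible} if $f=O(\kappa^{n/2}a)$.

\emph{Step 2: rounds and slots.} Let $\Xi$ consist of the coordinate vectors $e_i$ and the vectors $e_{ij}^\pm=(e_i\pm e_j)/\sqrt2$, $i<j$. Every symmetric matrix can be written as
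\[
S=\sum_{i<j,\,\pm}\Big(\frac1d\pm S_{ij}\Big)e_{ij}^\pm\otimes e_{ij}^\pm+\sum_i\Big(S_{ii}-\frac{d-1}d\Big)e_i\otimes e_i.
\]
The coefficients are positive near $S=\Id$. Divide $[0,1/2]$ into $n$ equal \emph{rounds}. Divide each round into equal \emph{slots}, one for each $e\in\Xi$.

Suppose that a round starts with $w=\PP\dv Z$, where $Z$ is symmetric and $Z=O(b^2)$ for some $b\le a$. We show that it ends in the same situation, with $b^2$ replaced by $\kappa^{1/2}b^2$. For a large constant $C_*$, the formula above gives functions $A_e=O(b)$ such that
\begin{equation}\label{dec}
Z+C_*b^2\Id=\sum_{e\in\Xi}A_e^2\,e\otimes e
\end{equation}
at the start of the round. Extend them to the round by $D_tA_e=0$.

Consider the slot $[t_0,t_1]$ of a direction $e$, and assume that $Z(t_0)=O(b^2)$. Choose $\xi\in\Z^d\setminus\{0\}$ orthogonal to $e$. Choose a cutoff $0\le\chi\le1$, compactly supported in $(t_0,t_1)$, with $|\chi'|\le C/\rho$. We require $\chi=1$ except on the two end intervals of length $\rho(t_1-t_0)/4$. These intervals, over all slots, form the set $E$. Put $c_\chi=\int\chi^2\ge1/C$.

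\emph{Step 3: the profile equations.} The unknown is $Y=(Z,\phi,W)$. Here $Z(t,x)$ is a symmetric matrix and $\phi(t,x)$ is a scalar. The vector $W(t,x,y)$ depends also on $y\in\R/2\pi\Z$, and its $y$-average $\langle W\rangle$ is zero. Norms of such functions include derivatives in $y$, and $\partial_y^{-1}$ is the primitive with zero average.

Let $D_t\Phi_0=0$ with $\Phi_0(t_0)=\xi\cdot x$, so that $\nabla\Phi_0=\xi+O(\kappa)$. Put
\[
\bar w=\PP\dv Z,\quad\bar u=v+\bar w,\quad\Phi=\Phi_0+\phi,\quad k=\nabla\Phi,\quad\cD=k+\epsilon\partial_y^{-1}\nabla_x,
\]
and
\begin{gather*}
Q=\dv_x\big(W\otimes W-\langle W\otimes W\rangle\big)-\partial_y\big((\partial_y^{-1}\dv_xW)W\big),\\
F=W\cdot\nabla\bar u+Q,\qquad H=-\cD\cdot F-\partial_i\bar u^j\,\cD_jW^i.
\end{gather*}
Write $\cD\cdot\cD=|k|^2+\epsilon\mathcal E$, and define
\[
\pi=\sum_{i=0}^{n-1}(-\epsilon|k|^{-2}\mathcal E)^i|k|^{-2}H.
\]
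Then $\cD\cdot\cD\pi-H$ carries a factor $\epsilon^n$. Consider the system $D_tY=\mathcal N(Y)$ given by
\begin{equation}\label{sys}
\begin{aligned}
D_tZ&=-\cL_{v,v}Z-\bar w\otimes\bar w-\chi^2\langle W\otimes W\rangle,\\
D_t\phi&=-\bar w\cdot k,\\
D_tW&=-\bar w\cdot\nabla_xW-F-\cD\pi.
\end{aligned}
\end{equation}
At time $t_0$ we take the given $Z$, together with $\phi=0$ and
\[
W^i=\cD_j\Big[\frac{e^i\xi^j-\xi^ie^j}{|\xi|^2}\sqrt{2/c_\chi}\,A_e\cos y\Big].
\]
At that time $k=\xi$. So $\cD\cdot W=0$ by antisymmetry, and $W=\sqrt{2/c_\chi}\,A_e\,e\cos y+O(\epsilon b)$.

\emph{Step 4: an approximate solution.} The system \eqref{sys} loses derivatives, so we perform only finitely many Picard iterations. Use the norms $\|Y\|_r=\|Z\|_r+b\|\phi\|_r+\|W\|_r$. Let $Y,Y'=O(b)$ in these norms, and suppose that $|k|,|k'|\ge1/2$. Then, for some $r_0=r_0(n)$,
\begin{equation}\label{lip}
\mathcal N(0)=0,\qquad\|\mathcal N(Y)-\mathcal N(Y')\|_r\le C_r\kappa^{1/2}\|Y-Y'\|_{r+r_0}.
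\end{equation}
Indeed, each term in the first and third equations is either linear in $(Z,W)$ with a factor $\nabla v=O(\kappa)$, or quadratic in $(Z,W)$. Its coefficients are smooth functions of $k$ and its derivatives. The second equation is linear in $Z$, and it is weighted by $b\le\kappa$. Each term contains at most two operators of order zero, which cost $\log^2\lambda$ by \eqref{CZ2}.

Define $Y^{(i)}$, with the initial data above, by $D_tY^{(0)}=0$ and $D_tY^{(i+1)}=\mathcal N(Y^{(i)})$. By \eqref{tr}, \eqref{lip} and induction,
\[
Y^{(i+1)}-Y^{(i)}=O(\kappa^{(i+1)/2}b),\qquad k^{(i)}=\xi+O(\kappa^{1/2}),\qquad 0\le i\le n.
\]
The first equation also gives $Z^{(i)}=O(b^2)$, again by induction. From now on $Y=Y^{(n)}$. It solves \eqref{sys} up to an error $O(\kappa^{n/2}b)$ in the weighted norms.

Since $W^{(n-1)}=W^{(0)}+O(\kappa^{1/2}b)$, we have
\[
D_tZ=-c_\chi^{-1}\chi^2A_e^2\,e\otimes e+O(\kappa^{1/2}b^2).
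\]
Integrate this along the flow of $v$ through all slots of the round, and use \eqref{dec}. At the end of the round, $Z+C_*b^2\Id=O(\kappa^{1/2}b^2)$. Adding a constant matrix to $Z$ does not change $\bar w$. This is the gain announced in Step 2.

Next we check the constraint. Put $\bar D_t=\partial_t+\bar u\cdot\nabla_x$. The second equation gives $\bar D_t\Phi=O(\kappa^{n/2})$. A direct computation shows that
\[
\bar D_t(\cD\cdot W)=\cD\cdot\bar D_tW-\partial_i\bar u^j\,\cD_jW^i+W\cdot\nabla\bar D_t\Phi.
\]
By the third equation, the right side equals $H-\cD\cdot\cD\pi$ up to negligible terms. It is therefore negligible. By \eqref{tr} for the field $\bar u$, so is $\cD\cdot W$.

\emph{Step 5: the perturbation.} For a function $G(t,x,y)$ write $G^\epsilon=G(t,x,\Phi/\epsilon)$. This is periodic in $x$, because $\nu/\epsilon=\lambda$ is an integer. If $\langle G\rangle=0$, then $\nabla G^\epsilon=\epsilon^{-1}(\partial_y\cD G)^\epsilon$. In particular
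\begin{equation}\label{divW}
\dv W^\epsilon=\epsilon^{-1}(\partial_y\cD\cdot W)^\epsilon,\qquad(\cD\pi)^\epsilon=\epsilon\nabla(\partial_y^{-1}\pi)^\epsilon.
\end{equation}
Let $G=O(b')$ be a vector with $\langle G\rangle=0$, and put $G_1=\partial_y^{-1}G\otimes k/|k|^2$. Then $G^\epsilon=\epsilon\dv G_1^\epsilon-\epsilon(\dv_xG_1)^\epsilon$. Repeating this $n$ times, we obtain $G^\epsilon=\epsilon\dv S^\epsilon+\epsilon^n\tilde G^\epsilon$ with $S,\tilde G=O(b')$. So the spatial mean of $G^\epsilon$ is at most $C\epsilon^nb'$. For $n>N$, \eqref{CZ2} also gives
\begin{equation}\label{osc}
\|\cR\PP G^\epsilon\|_0\le Cb'\epsilon\log\lambda.
\end{equation}

On the slot we define $w=\bar w+\chi\PP W^\epsilon$. At both ends of the slot $w=\bar w$, so $w$ is continuous on $[0,1/2]$. By \eqref{divW} and the bound on the mean,
\begin{equation}\label{proj}
\|\nabla^r(\PP W^\epsilon-W^\epsilon)\|_0\le C_r\lambda^2\kappa^{n/2}a\epsilon^{-r}.
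\end{equation}
After $n$ rounds $w(1/2)$ is negligible. On $[1/2,1]$ we set $w(t)=2(1-t)w(1/2)$. The first bound in \eqref{goal} follows if $n\ge4N$.

\emph{Step 6: the error.} Let $R$ be the result of applying $\cR$ to
\begin{equation}\label{res}
\partial_tw+\PP\dv(v\otimes w+w\otimes v+w\otimes w).
\end{equation}
On a slot, the identity $k\cdot W=\cD\cdot W-\epsilon\partial_y^{-1}\dv_xW$ and the chain rule give
\begin{align*}
\dv(W^\epsilon\otimes W^\epsilon)&=\dv\langle W\otimes W\rangle+Q^\epsilon+\epsilon^{-1}\big(\partial_y((\cD\cdot W)W)\big)^\epsilon,\\
\bar D_t(W^\epsilon)&=(\bar D_tW)^\epsilon+\epsilon^{-1}(\bar D_t\Phi)(\partial_yW)^\epsilon.
\end{align*}
Use these identities, \eqref{divW}, \eqref{proj} and Lemma~\ref{Lpot}. Up to a remainder, \eqref{res} equals
\begin{multline*}
\PP\dv\big(D_tZ+\cL_{v,v}Z+\bar w\otimes\bar w+\chi^2\langle W\otimes W\rangle\big)\\
+\PP\big(\chi'W+\chi(\bar D_tW+W\cdot\nabla\bar u)+\chi^2Q\big)^\epsilon.
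\end{multline*}
By \eqref{sys} and the second identity in \eqref{divW}, this equals
\[
\PP\big(\chi'W+(\chi^2-\chi)Q\big)^\epsilon
\]
up to another remainder.

Each remainder comes from a negligible quantity. It is obtained by the substitution $y=\Phi/\epsilon$ and a fixed number of derivatives, projections and multiplications by factors of size at most $C\lambda$. Its contribution to $\|R\|_0$ is therefore at most $C\lambda^{c'}\kappa^{n/2}$, where $c'$ is an absolute constant. The same holds for the whole of \eqref{res} on $[1/2,1]$. Fix $n\ge2(c'+2)N$. These contributions are then at most $\kappa^N$, if $\kappa_*$ is small.

The function $\chi'W+(\chi^2-\chi)Q$ vanishes for $t\notin E$, has zero average in $y$, and is $O(a/\rho)$. By \eqref{osc} it contributes at most $Ca\epsilon\rho^{-1}\log\lambda\le a\epsilon/(\kappa\rho)$. This proves \eqref{goal}. All transport equations were solved forward in time, so $w(t)$ depends on $v$ only through $v|_{[0,t]}$, and it does so measurably. \qed

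\end{document}
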